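\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
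\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}

\title{Bernstein--Sato polynomials for an isolated hypersurface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the isolated complex hypersurface singularities of dimension at least two on which Bernstein--Sato polynomials exist. On a simple (ADE) singularity every nonzero function has one. On any other singularity, no nonzero function vanishing at the singular point has one. No grading is assumed. Consequently, an isolated hypersurface singularity that is a direct summand of a regular ring, such as a quotient of a smooth variety by a reductive group, must be simple. The proofs use polar surfaces and reduction modulo $p$ in one direction, and Dunkl operators in the other.
\end{abstract}

\maketitle

\section{Introduction}

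Let $R$ be a commutative $\C$-algebra, and let $D_R=\bigcup_i D_R^i$ be its ring of differential operators, filtered by order. An element $g\in R$ \emph{has a Bernstein--Sato polynomial} if there are $P(s)\in D_R[s]$ and $0\neq b(s)\in\C[s]$ such that
\begin{equation}\label{e:BS}
P(n)\,g^{n+1}=b(n)\,g^n\quad\text{for all integers } n\geqslant 0\,.
\end{equation}
Bernstein \cite{Ber} proved that such an equation always exists in a polynomial ring, and the same holds in any smooth algebra \cite{Bjo}. The equation lets differential operators divide by $g$. It is a basic source of finiteness theorems for $D$-modules and of invariants of singularities; see the survey \cite{AJN}.

On a singular ring there may be too few operators for this. Bernstein, Gel'fand, and Gel'fand \cite{BGG} found that the cone over the Fermat cubic curve has no operator of negative degree, so that \eqref{e:BS} fails for homogeneous $g$ of positive degree. Vigu\'e \cite{Vig} extended the vanishing to cones over all smooth plane curves of degree at least three. For these rings, Diethorn, Jeffries, Miller, Packauskas, Pollitz, Rahmati, and Vassiliadou \cite{DJM} computed generators and resolutions of $D^2_R$ and $D_R^3$. Mallory \cite{Mal} showed that rational singularities are no remedy, since the cone over a cubic surface has no operator of negative degree. By work of H\"oring, Liu, and Shao \cite{HLS}, neither does the cone over any smooth hypersurface of degree at least three and dimension at least two.

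In the positive direction, \`Alvarez Montaner, Huneke, and N\'u\~nez-Betancourt \cite{AHN} obtained \eqref{e:BS} for direct summands of polynomial rings. Further cases come from versions of Bernstein's inequality \cite{AHJ,JL}. For isolated hypersurface singularities, these results leave a wide gap: the negative ones need a homogeneous equation or tangent cone with an isolated singularity, and the positive ones need a special presentation of the ring.

We close this gap. The dividing line is the list of simple singularities $A_n$, $D_n$, $E_6$, $E_7$, $E_8$. The main result combines Theorems~\ref{t:negative} and~\ref{t:positive} with Proposition~\ref{p:onesided}.

\begin{introthm}\label{t:main}
Let $(R,\m)$ be the local ring of a complex algebraic hypersurface of dimension $d\geqslant 2$ at an isolated singular point. The following are equivalent.
\begin{enumerate}[\rm (1)]
\item $R$ is a simple singularity.
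\item There are integers $N,k$ such that $\m^N\subseteq D_R^{kn}\,\m^n\, D_R^{kn}$ for all $n\geqslant 1$.
\item Every nonzero element of $R$ has a Bernstein--Sato polynomial.
\item Some nonzero element of $\m$ has a Bernstein--Sato polynomial.
\end{enumerate}
When these conditions hold, $R$ is a simple $D_R$-module.
\end{introthm}

Condition (2) is a weak form of the linear simplicity studied in \cite{AHJ,JL}. Combining the theorem with \cite{AHN} gives a statement in which differential operators do not appear.

\begin{introcor}\label{c:summand}
Let $R$ be as in Theorem~\ref{t:main}. If $R$ is a subring, and an $R$-module direct summand, of a regular domain essentially of finite type over $\C$, then $R$ is a simple singularity. In particular, every isolated hypersurface singularity on the quotient of a smooth affine variety by a reductive group is simple.
\end{introcor}

We do not prove the converse of the last assertion of Theorem~\ref{t:main}; see Question~\ref{q:simple}.

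\subsection{Methods}

\subsubsection{Polar surfaces and reduction modulo $p$}
Suppose $R$ is not simple, and let $U$ be the smooth locus. A general polar surface carries a distinguished two-form with a pole at the singular point. From it we produce, modulo each large prime $p$, an arc in $T^*U$ along which every regular function is bounded, although the Liouville form equals $dt/t$.

The Azumaya property of differential operators in characteristic $p$ \cite{BMR} converts this bound on functions into a bound on operators. It follows that operators can divide by $g$ only $O(p^{1-1/d})$ times in a row. Equation \eqref{e:BS} would allow a fixed proportion of $p$ consecutive divisions.

\subsubsection{Dunkl operators}
A simple singularity has an equation $u_1^2+\dots+u_m^2=\Phi(z_1,z_2)$, where $\Phi$ is the discriminant of a reflection group of rank two. We build differential operators on it from Dunkl operators \cite{Dun}, replacing their parameter $c$ by the degree of a spherical harmonic in $u$, suitably shifted. This is possible because of the well-known symmetry $c\leftrightarrow 1-c$; see, for example, \cite{BEG}. We then derive a two-sided functional equation of the kind introduced by Jeffries and Lieberman \cite{JL}.

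\subsection{Convention}
A product of subsets of a ring denotes the additive span of the products. Thus $D^a\m^nD^a$ consists of finite sums of composite operators. The word \emph{simple}, applied to a singularity, always refers to the ADE list.

\subsection{Outline}
Section~\ref{s:background} collects background, including a dimension estimate used in both directions. Section~\ref{s:arcs} constructs the arcs, and Section~\ref{s:negative} uses them to prove (4)$\Rightarrow$(1). Section~\ref{s:positive} proves (1)$\Rightarrow$(2)$\Rightarrow$(3) and completes the proofs.

\section{Background}\label{s:background}

\subsection{Differential operators}

\begin{notation}\label{n:main}
Let $X$ be an irreducible affine open neighborhood of the origin in a hypersurface $\{f=0\}\subseteq\mathbb{A}_\C^{d+1}$, with $d\geqslant 2$. We assume that the origin is the only singular point of $X$, so $X$ is normal, and we shrink $X$ whenever convenient. Set
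\[
U=X\smallsetminus\{0\},\qquad R=\cO_{X,0},\qquad D=D_R\,.
\]
Write $f_i=\del f/\del x_i$, $J=(f_0,\dots,f_d)$, and $J^{[n]}=(f_0^n,\dots,f_d^n)$. Fix $e$ such that $J$ contains the $e$th power of the ideal of the origin in $\cO(X)$. Then $J^{[n]}$ contains its $e(d+1)n$th power.
\end{notation}

\begin{chunk}\label{c:basics}
We use the following standard facts. Each $D^i$ is a finitely generated $R$-module whose formation commutes with localization and completion. One has
\[
\m^{a+i}D^i\subseteq D^i\m^a\quad\text{and}\quad D^i\m^{a+i}\subseteq\m^aD^i\,.
\]
Since $U$ is smooth, a nonzero ideal of $R$ stable under all derivations contains a power of $\m$. For $g\neq0$, the ring $D[s]$ acts on $R_g[s]\,g^s$, and \eqref{e:BS} is equivalent to the identity $P(s)g^{s+1}=b(s)g^s$ in this module.
\end{chunk}

\subsection{Simple singularities}

\begin{chunk}\label{c:ADE}
The singularity $R$ is \emph{simple} if its completion is defined by $u_1^2+\dots+u_{d-1}^2-\Phi(z_1,z_2)$, where $\Phi$ is an ADE plane curve singularity. The \emph{corank} of $f$ is the corank of its Hessian matrix at the origin. Corank at most one implies simplicity, and adding or removing squares of new variables does not affect simplicity; see \cite[\S I.2.4]{GLS}.

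For each ADE type there is a finite group $W\subset\mathrm{GL}(\fh)$, with $\fh=\C^2$, generated by reflections of order two, such that
\[
\C[\fh]^W=\C[z_1,z_2]\quad\text{and}\quad \Phi=\delta^2\,.
\]
Here $\delta$ is the product of linear forms defining the reflecting lines. For $A_n,D_n,E_6,E_7,E_8$ one takes $G(n+1,n+1,2)$, $G(2n-4,n-2,2)$, $G_{12}$, $G_{13}$, $G_{22}$, respectively; see \cite{Ban,BFI}.
\end{chunk}

\subsection{Reduction modulo $p$}

\begin{chunk}
A finite collection of varieties, maps, bundles, and sections over $\C$ is defined over a finitely generated $\mathbb{Z}$-subalgebra of $\C$. A \emph{general reduction} is the base change to $\kk=\overline{\mathbb{F}}_p$ at a closed point in a suitable dense open subset of its spectrum. General reductions exist for all large $p$. They preserve integrality, smoothness, normality, normal crossings, intersection numbers, and orders of poles. We keep the same names for the reduced objects.
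\end{chunk}

\begin{chunk}\label{c:azumaya}
On a reduction of $U$, let $\cD_U$ be the sheaf of crystalline differential operators. In \'etale coordinates it is the algebra $\cO_U\langle\del_1,\dots,\del_d\rangle$, without divided powers. Set $\cD=\Gamma(U,\cD_U)$. Any finite set of elements of $D$ reduces to a subset of $\cD$.

By \cite[Lemma 1.3.2 and Theorem 2.2.3]{BMR}, the rules
\[
\psi(h)=h^p\quad(h\in\cO_U),\qquad \psi(\eta)=\eta^p-\eta^{[p]}\quad(\eta\in T_U)
\]
define a ring isomorphism from $\cO_{T^*U}$ onto the center of $\cD_U$, and $\cD_U$ is Azumaya of rank $p^{2d}$ over its center. Therefore each $Q\in\cD$ has a reduced characteristic polynomial $\chi_Q$ of degree $p^d$. Its coefficients have the form $\psi(\sigma)$ with $\sigma\in\Gamma(T^*U,\cO)$.

Suppose the sections of $\cD_U$ over an affine open set act on a vector space of dimension $p^d$ over a field $F$, with the center acting by scalars. Then they span all $F$-linear endomorphisms, and the characteristic polynomial of $Q$ is the image of $\chi_Q$.
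\end{chunk}

\subsection{A dimension estimate}

The next lemma adapts Joseph's proof of Bernstein's inequality; see \cite[Chapter 9]{Cou}. Let $(A,\mathcal{A})$ be either $(R,D)$ or the pair $(\cO(X),\cD)$ on a general reduction. Let $K$ be an extension of the ground field. Write $\Delta^n\subseteq\mathcal{A}\otimes K$ for the $K$-span of all products of elements of $A$ and at most $n$ derivations of $A$.

\begin{lemma}\label{l:dimension}
Let $L'$ be a subspace of an $\mathcal{A}\otimes K$-module, and let $n\geqslant1$, with $n<p$ in characteristic $p$. If $\dim_K\Delta^{2n}L'<\binom{n+d}{d}$, then $J^{[4n]}L'=0$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove $f_0^{4n}L'=0$, and we may assume $f_0\neq0$ in $A$. Where $f_0\neq 0$, the functions $x_1,\dots,x_d$ are \'etale coordinates. Let $\del_1,\dots,\del_d$ be the dual vector fields. Each $\eta_j=f_0\del_j$ is a derivation of $A$. For $i\geqslant 0$ we have the identity of operators
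\begin{equation}\label{e:clear}
\bigl(f_0\eta_j-i\,\eta_j(f_0)\bigr)f_0^{i}=f_0^{i+2}\del_j\,.
\end{equation}
By induction, $f_0^{2|\beta|}\del^\beta\in\Delta^{|\beta|}$. So the $\binom{n+d}{d}^2$ linearly independent operators $f_0^{2n}x^\alpha\del^\beta$, with $|\alpha|,|\beta|\leqslant n$, all map $\Delta^nL'$ to $\Delta^{2n}L'$. By the hypothesis, some nonzero linear combination of them kills $\Delta^nL'$.

As $\Delta^nL'$ is an $A$-module, commutators of this combination with the $x_j$ also kill it. Iterating, we find a nonzero $h\in K[x_1,\dots,x_d]$ of degree at most $n$ with $f_0^{2n}h\,\Delta^nL'=0$.

If a function kills $\Delta^{l}L'$, its image under $\eta_j$ kills $\Delta^{l-1}L'$. Hence, by \eqref{e:clear}, if $f_0^ih$ kills $\Delta^lL'$, then $f_0^{i+2}\del_j(h)$ kills $\Delta^{l-1}L'$. After at most $n$ such steps, $h$ has been replaced by a nonzero constant.
\end{proof}

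\section{Bounded arcs in the cotangent bundle}\label{s:arcs}

In this section $R$ is not simple, so $f$ has corank at least two.

\subsection{The polar surface}

\begin{definition}
On a reduction of $X$, a \emph{logarithmic arc} is a $\kk((t))$-point $\gamma=(x(t),\xi(t))$ of $T^*U$ such that $x(t)$ specializes to the origin and $\xi(t\dot x)=1$. Here $\xi(t)$ is a covector at $x(t)$, and $\dot x=dx/dt$. The arc is \emph{bounded} if $\sigma(\gamma)\in\kk[[t]]$ for every $\sigma\in\Gamma(T^*U,\cO)$.
\end{definition}

The goal of the section is the following.

\begin{proposition}\label{p:arc}
If $R$ is not simple and $X$ is small enough, then every general reduction of $X$ has a bounded logarithmic arc.
\end{proposition}

\begin{chunk}
Choose general linear coordinates $(z_1,z_2,z_3,u_1,\dots,u_{d-2})$ on $\mathbb{A}^{d+1}$, and set
\[
\Sigma=X\cap\{f_{u_1}=\dots=f_{u_{d-2}}=0\},\qquad \Sigma^*=\Sigma\smallsetminus\{0\}\,.
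\]
Thus $\Sigma^*$ is the preimage of a general plane under the Gauss map $U\to\mathbb{P}^d$. By Bertini's theorem it is smooth of pure dimension two. So $\Sigma$ is a complete intersection surface through the origin with at most an isolated singularity, and hence is normal. Shrinking $X$, we assume $\Sigma$ is irreducible.

Along $\Sigma^*$, the covector $df=\sum f_{z_i}dz_i$ is nowhere zero. Therefore $dz_1,dz_2,dz_3$ span a rank two subbundle
\[
\cF=\cO_{\Sigma^*}^3/(df)\subseteq\Omega_U|_{\Sigma^*}\,.
\]
Its determinant is freely generated by
\[
\varpi=\frac{dz_1\wedge dz_2}{f_{z_3}}=\frac{dz_2\wedge dz_3}{f_{z_1}}=\frac{dz_3\wedge dz_1}{f_{z_2}}\,.
\]
Let $\iota\colon\cF\to\Omega_{\Sigma^*}$ be restriction of forms. Through $\iota$ we also regard $\varpi$ as a two-form on $\Sigma^*$.

By a \emph{resolution} we mean a resolution $Y\to\Sigma$ that is an isomorphism over $\Sigma^*$ and whose reduced fiber $E$ over the origin is a simple normal crossing divisor.
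\end{chunk}

\begin{chunk}\label{c:corank2}
Suppose $f$ has corank two. Its Hessian is then nondegenerate in the $u$-directions. So $\{f_{u_1}=\dots=f_{u_{d-2}}=0\}$ is a smooth threefold near the origin, with \'etale coordinates $z_1,z_2,z_3$. By the splitting lemma, $f$ is formally equivalent to its restriction to this threefold plus a sum of squares. Thus $\Sigma$ is a hypersurface singularity that is not simple. After shrinking $X$, the map $\iota$ is an isomorphism and $\varpi$ generates the canonical module of $\Sigma$.
\end{chunk}

Part (b) below is a case of Teissier's transversality theorem for polar varieties \cite{Tei}. We include the short proof.

\begin{lemma}\label{l:polar}
Suppose $f$ has corank at least three.
\begin{enumerate}[\rm (a)]
\item One has $J\cO_{\Sigma,0}\subseteq\m^2\cO_{\Sigma,0}$.
\item Along every nonconstant arc in $\Sigma$ centered at the origin, $\min_i\ord(z_i)=\ord(\m)$.
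\end{enumerate}
\end{lemma}

\begin{proof}
The linear parts of the partial derivatives of $f$ span a space of dimension at most $d-2$. By generality, this space is spanned by the linear parts of the $f_{u_j}$. This gives (a).

For (b), we may assume $d\geqslant3$. Consider the pairs $(\ell,H)$ obtained as limits of $(\C x,T_xX)$ as $x\in U$ tends to the origin. They form the fiber over the origin of the closure of a $d$-dimensional graph, so they depend on at most $d-1$ parameters. For a fixed pair, the linear spaces $V$ of dimension $d-2$ with $\ell\subseteq V\subseteq H$ depend on at most $2(d-3)$ parameters. Since
\[
(d-1)+2(d-3)<3(d-2)=\dim\mathrm{Gr}(d-2,d+1)\,,
\]
the general space $V=\{z_1=z_2=z_3=0\}$ satisfies $\ell\subseteq V\subseteq H$ for no pair. Along an arc in $\Sigma$ we have $V\subseteq H$. Hence $\ell\not\subseteq V$, which is the assertion.
\end{proof}

\begin{chunk}\label{c:corank3}
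In corank at least three, Lemma~\ref{l:polar}(b) lets us shrink $X$ so that $z_1,z_2,z_3$ have no common zero on $\Sigma^*$. Choose a resolution on which
\[
(z_1,z_2,z_3)\cO_Y=\cO_Y(-Z)\quad\text{and}\quad J\cO_Y=\cO_Y(-Z')\,.
\]
By the lemma, $G=Z'-2Z$ is effective.
\end{chunk}

\begin{lemma}\label{l:pole}
The form $\varpi$ has a pole along some component of $E$.
\end{lemma}

\begin{proof}
In corank two this follows from \ref{c:corank2}, because a Gorenstein surface singularity is canonical only if it is smooth or simple.

In corank at least three, use the resolution of \ref{c:corank3}. Since $Z^2<0$, the map $[z_1:z_2:z_3]\colon Y\to\mathbb{P}^2$ is nonconstant on some component $C$ of $E$. After renumbering, $z_1$ and $z_2$ vanish along $C$ to the same order as $Z$, and $z_2/z_1$ is nonconstant on $C$. Then $\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}$ has a simple pole along $C$. This form equals $\frac{f_{z_3}}{z_1z_2}\varpi$, and $f_{z_3}/(z_1z_2)$ is regular at the generic point of $C$ because $G\geqslant0$.
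\end{proof}

Whether $\varpi$ has only simple poles does not depend on the resolution. We treat the two possibilities in turn.

\subsection{Simple poles}

\begin{lemma}\label{l:lattice}
Suppose $\varpi$ has at most simple poles. On a suitable resolution, $\cF$ extends to a vector bundle $\cL$ such that
\begin{enumerate}[\rm (a)]
\item $\det\cL=\cO_Y\,\varpi$;
\item $\iota$ extends to a map $\cL\to\Omega_Y^1(\log E)$; and
\item for each component $C$ of $E$, the residue map $\cL|_C\to\cO_C$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
In corank two, $\Sigma$ is Gorenstein and log canonical but not canonical. It is therefore a simple elliptic singularity or a cusp \cite[Chapter 4]{KM}. On the minimal resolution, blown up once if its exceptional curve has a node, $\varpi$ generates $\omega_Y(E)$. Take $\cL=\Omega^1_Y(\log E)$.

In corank at least three, use the resolution of \ref{c:corank3} and put
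\[
\cL_0=\bigl(\cO_Y^3/\cO_Y(Z')\,df\bigr)\otimes\cO_Y(Z)\,.
\]
This is a vector bundle extending $\cF$, with $\det\cL_0=\cO_Y(-G)\varpi$. It is generated locally by the $dz_i/r$, where $r$ is an equation of $Z$. Hence $\iota(\cL_0)\subseteq\Omega^1_Y(\log E)$. Define
\[
\cL=\{\xi\in\cL_0(G)\mid\iota(\xi)\in\Omega_Y^1(\log E)\}\,.
\]

Near a point of $E$, some $z_i$ is an equation of $Z$. Then $e_1=dz_i/z_i$ is a section of $\cL_0$, and $\iota(e_1)$ has nonzero constant residue along each component of $E$ through the point. We can therefore choose local bases $e_1,e_2$ of $\cL_0$ and $\iota(e_1),\varepsilon$ of $\Omega^1_Y(\log E)$ with $\iota(e_2)=a\varepsilon$ for some function $a$. Let $h$ be an equation of $G$. Since $e_1\wedge e_2$ is a unit multiple of $h\varpi$, and $\varpi$ has at most simple poles, $h$ divides $a$. Thus $e_1,e_2/h$ is a local basis of $\cL$, and all three properties follow.
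\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:arc} when $\varpi$ has only simple poles]
Pass to a general reduction of the data in Lemma~\ref{l:lattice}. By (a) and (c), each $\cL|_C$ is an extension of $\cO_C$ by $\cO_C$.

Let $\sigma\in\Gamma(T^*U,\cO)$ be homogeneous of degree $n$ on the fibers. It restricts to a section of $\Sym^n(\cL^\vee)$ over $Y\smallsetminus E$. Suppose its polar divisor $B$ is nonzero. The intersection form of $E$ is negative definite, so some component $C$ of $B$ has $B\cdot C<0$. The leading term of $\sigma$ is a nonzero section of $\Sym^n(\cL^\vee)(B)|_C$. This bundle is filtered by copies of $\cO_C(B)$, which has negative degree, so we have a contradiction. Thus $\sigma$ extends to a regular function on the total space of $\cL$.

Take an arc in $Y$ meeting a component of $E$ transversally at a general point, and let $x(t)$ be its image in $X$. By (c) there is a regular section $\xi$ of $\cL$ along the arc for which $\xi(t\dot x)$ is a unit. Dividing $\xi$ by this unit gives a bounded logarithmic arc.
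\end{proof}

\subsection{Poles of higher order}

\begin{lemma}\label{l:tensor}
Suppose $\varpi$ has a pole of order at least two along $C$. Then for some $k\geqslant 1$ there is a section $\tau\in H^0(\Sigma^*,\Sym^k\cF)$ such that $\iota(\tau)$, as a rational section of $\Sym^k\Omega^1_Y(\log E)$, has a pole along $C$.
\end{lemma}

\begin{proof}
The module $M_k=H^0(\Sigma^*,\Sym^k\cF)$ is finitely generated and reflexive over $\cO(\Sigma)$. It is identified with its dual by the pairing determined by
\[
\langle\xi^k,\xi'^k\rangle\,\varpi^k=(\xi\wedge\xi')^k\,.
\]
Choose parameters $a_1,a_2$ of $\cO_{\Sigma,0}$. The completion $B$ of this ring is Gorenstein and finite over $B_0=\C[[a_1,a_2]]$, so $\Hom_{B_0}(B,B_0)$ is freely generated by one map $T$. The completion $\widehat{M}_k$ has depth two, so it is free over $B_0$. Hence there is a surjection $\widehat{M}_k\to B_0$, and it has the form $T\circ\phi$ with $\phi\in\Hom_B(\widehat M_k,B)$. The image of $\phi$ cannot lie in $(a_1,a_2)B$. Consequently there are $\tau,\tau'\in M_k$ with $\langle\tau,\tau'\rangle\notin(a_1,a_2)B$.

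By Izumi's theorem \cite{Izu}, functions vanishing to sufficiently high order along $C$ lie in $(a_1,a_2)B$. Thus $\ord_C\langle\tau,\tau'\rangle\leqslant c_0$ for a constant $c_0$ independent of $k$.

If neither $\iota(\tau)$ nor $\iota(\tau')$ has a pole along $C$, then $\langle\tau,\tau'\rangle\varpi^k$ is a regular section of $\omega_Y(E)^{k}$ at the generic point of $C$. This forces $\ord_C\langle\tau,\tau'\rangle\geqslant k$. So any $k>c_0$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:arc} in the remaining case]
Take $\tau$ as in Lemma~\ref{l:tensor}, and pass to a general reduction with $p>k+1$. In coordinates $(w,y)$ at a general point of $C=\{w=0\}$, write
\[
\iota(\tau)=w^{-a}\sum_{j=0}^k\tau_j(w,y)\Bigl(\frac{dw}{w}\Bigr)^{k-j}dy^j,\qquad a\geqslant1\,,
\]
with the $\tau_j$ regular and not all divisible by $w$. Let $j$ be the least index with $w\nmid\tau_j$. By generality of the point, $\tau_j(0,0)\neq0$. Let $x(t)$ be the image in $X$ of the arc $w=t^{k+1}$, $y=t$. Evaluating $\tau$ on the vector $t\dot x$ gives a series $\phi$ of order $j-a(k+1)<0$.

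Along the arc, $\tau$ is a binary form of degree $k<p$. It splits into linear factors over an extension of $\kk((t))$ of degree prime to $p$. After replacing $t$ by a root of order prime to $p$, we may thus write
\[
\tau=\phi\,\xi_1\cdots\xi_k,\qquad \xi_i(t\dot x)=1,\qquad \ord\phi<0\,.
\]
Each $\gamma_i=(x,\xi_i)$ is a logarithmic arc.

Let $\sigma\in\Gamma(T^*U,\cO)$ be homogeneous of degree $n$. The resultant of $\sigma|_\cF$ and $\tau$ is a regular function on $\Sigma^*$, hence on the normal surface $\Sigma$. Its value along the arc is $\phi^n\prod_i\sigma(\gamma_i)$. Therefore
\begin{equation}\label{e:product}
\sigma(\gamma_1)\cdots\sigma(\gamma_k)\in\kk[[t]]\,.
\end{equation}

Suppose no $\gamma_i$ is bounded. For each $i$, choose a homogeneous $\sigma_i$ with a pole along $\gamma_i$. These have positive degree because $X$ is normal, so after taking powers they have the same degree. A general $\kk$-linear combination of them has a pole along every $\gamma_i$. This contradicts \eqref{e:product}.
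\end{proof}

\section{Singularities that are not simple}\label{s:negative}

\subsection{From bounded arcs to operators}

\begin{proposition}\label{p:modp}
Suppose a general reduction of $X$ has a bounded logarithmic arc. Let $n<p$ satisfy $\binom{n+d}{d}>p^{d-1}$. Then no element of the left ideal $\cD J^{[4n]}$ fixes a nonzero rational function on $X$.
\end{proposition}

\begin{proof}
Let $\gamma=(x(t),\xi(t))$ be the arc. We may assume $f_0(x(t))\neq0$, so that $x_1,\dots,x_d$ are \'etale coordinates at $x(t)$.

\emph{Step 1: a module attached to the arc.} Choose a basis $c_2,\dots,c_d$ of $\ker\xi\subset\kk((t))^d$. Since $\xi(t\dot x)=1$, the vectors $\dot x,c_2,\dots,c_d$ form a basis of $\kk((t))^d$. By \'etaleness, the substitution
\[
(x_1,\dots,x_d)\longmapsto (x_1(t),\dots,x_d(t))+\sum_j y_jc_j
\]
extends uniquely to a homomorphism $\cO(X_{f_0})\to\kk((t))[[y_2,\dots,y_d]]$ lifting the arc. Its Jacobian matrix is invertible. So each vector field $\eta$ on $X_{f_0}$ extends uniquely to a derivation $a\del_t+\sum a_j\del_{y_j}$. By the choice of the $c_j$, we have $a|_{y=0}=t\,\xi(\eta)$.

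Let $s$ be an indeterminate, and put $K=\kk(s)$, $O=K[[t^p]]$, and $F=K((t^p))$. The sections of $\cD_U$ over $X_{f_0}$ act $F$-linearly on
\[
M=\frac{K((t))[y_2,\dots,y_d]}{(y_2^p,\dots,y_d^p)}\;t^s\,,\qquad \dim_FM=p^d\,.
\]
On $M$ we have $\del_{y_j}^p=0$ and $\del_t^p=(s^p-s)t^{-p}$. Since $\psi$ is additive and $\psi(h\eta)=h^p\psi(\eta)$, the element $\psi(\eta)$ acts as $(s^p-s)\xi(\eta)^p$. If $\sigma=\sum_i\sigma_i$ is the decomposition of a function on $T^*U$ by fiber degree, it follows that
\begin{equation}\label{e:center}
\psi(\sigma)\ \text{ acts on $M$ as }\ \sum_i(s^p-s)^i\,\sigma_i(\gamma)^p\,.
\end{equation}
This scalar lies in $O$ because $\gamma$ is bounded.

\emph{Step 2: a chain of lattices.} By \ref{c:azumaya} and \eqref{e:center}, every element of $\cD$ has trace in $O$. Moreover, $\cD$ spans $\End_F(M)$, since the sections over $X_{f_0}$ are obtained from $\cD$ by inverting $f_0^p$. Choose a basis of $\End_F(M)$ in the image of $\cD$. The $O$-algebra $\Lambda$ generated by this image lies in the $O$-span of the dual basis for the trace form. So $\Lambda$ is a finitely generated $O$-module. Hence
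\[
\Gamma_j=\sum_{i\geqslant j}\Lambda\,t^{s+i}
\]
defines a descending chain of $\cD$-stable $O$-lattices in $M$, with $\Gamma_{j+p}=t^p\Gamma_j$.

Substituting $s+1$ for $s$, both in the coefficients and in $t^s$, defines a bijection of $M$. It commutes with $\cD$, is semilinear over $K$, and carries $\Gamma_j$ onto $\Gamma_{j+1}$. So the quotients $\Gamma_j/\Gamma_{j+1}$ all have the same dimension over $K$. Since $\dim_K\Gamma_0/\Gamma_p=p^d$, that dimension is $p^{d-1}$. Lemma~\ref{l:dimension} now gives
\[
J^{[4n]}\,\Gamma_j\subseteq\Gamma_{j+1}\quad\text{for all }j\,.
\]

\emph{Step 3: specialization.} Let $Q\in\cD J^{[4n]}$. Then $Q$ is nilpotent on $\Gamma_0/t^p\Gamma_0$. So if $\psi(\sigma)$ is a nonleading coefficient of $\chi_Q$, the scalar in \eqref{e:center} lies in $t^pO$. In particular, $\sigma_0(x(t))$ vanishes at $t=0$.

The function field $\kk(X)$ has dimension $p^d$ over $\kk(X)^p$, and $\psi(\sigma)$ acts on it as $\sigma_0^p$. By \ref{c:azumaya}, the determinant of $1-Q$ on $\kk(X)$ is therefore a regular function on $U$ whose restriction to the arc is congruent to $1$ modulo $t$. It is nonzero, so $1-Q$ is injective on $\kk(X)$.
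\end{proof}

\subsection{Nonexistence of Bernstein--Sato polynomials}

\begin{theorem}\label{t:negative}
If $R$ is not simple, then no nonzero element of $\m$ has a Bernstein--Sato polynomial.
\end{theorem}

\begin{proof}
Suppose $0\neq g\in\m$ satisfies $P(s)g^{s+1}=b(s)g^s$, with $b$ monic. Shrink $X$ so that $g$ and the coefficients of $P$ are defined on $X$, and so that Proposition~\ref{p:arc} applies. In a general reduction, $g\neq 0$ and \eqref{e:BS} holds with $P(s)\in\cD[s]$. Put
\[
n=\bigl\lceil(d!\,p^{d-1})^{1/d}\bigr\rceil\quad\text{and}\quad l=4e(d+1)n\,.
\]
Then $\binom{n+d}{d}>p^{d-1}$ and $g^l\in J^{[4n]}$. Since $l=O(p^{1-1/d})$, for large $p$ we have $n<p$ and $l(1+\deg b)\leqslant p$.

The polynomial $b$ has at most $\deg b$ roots in $\mathbb{F}_p$. So there is an integer $j\geqslant0$ such that none of $b(j),\dots,b(j+l-1)$ vanishes in $\kk$. The operator
\[
Q=\frac{P(j)P(j+1)\cdots P(j+l-1)}{b(j)b(j+1)\cdots b(j+l-1)}\;g^l
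\]
belongs to $\cD J^{[4n]}$ and fixes $g^j$. This contradicts Propositions~\ref{p:arc} and~\ref{p:modp}.
\end{proof}

\section{Simple singularities}\label{s:positive}

\subsection{Operators from reflection groups}

\begin{notation}
Take $W$, $\fh$, $\delta$, and $\Phi$ as in \ref{c:ADE}. Give $S=\C[z_1,z_2]=\C[\fh]^W$ its grading as a subring of $\C[\fh]$. Let $\epsilon$ be the Euler derivation, and let $r=\deg\delta$ be the number of reflections. Put $m=d-1$, $\kappa=(m-2)/2$, and
\[
A=S[u_1,\dots,u_m]/(u_1^2+\dots+u_m^2-\Phi)=\bigoplus_{\ell\geqslant0}S\otimes H_\ell\,,
\]
where $H_\ell$ is the space of harmonic polynomials of degree $\ell$ in $u$. The second order operator
\[
\Theta=\kappa^2-\sum_{i<j}(u_i\del_{u_j}-u_j\del_{u_i})^2\in D_A
\]
acts on $S\otimes H_\ell$ as $(\ell+\kappa)^2$.

Let $\nu$ be an indeterminate, and set $b_\pm=\frac14\pm\frac\nu2$. The ring $D_{S_\Phi}[\nu]$ acts on $\Phi^{b_\pm}S_\Phi[\nu]$. Let $\cB'$ be the subring preserving both $\Phi^{b_+}S[\nu]$ and $\Phi^{b_-}S[\nu]$. It is stable under $\nu\mapsto-\nu$, and $\cB'=\cB\oplus\nu\cB$, where $\cB$ is its even part. Note that $\cB$ contains $S$ and $\epsilon$, and that $\nu^2$ is central in $\cB$.
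\end{notation}

\begin{lemma}\label{l:lift}
There is a homomorphism $\cB\to D_A$ that is the identity on $S$ and sends $\nu^2$ to $\Theta$. The image of $P$ acts on $S\otimes H_\ell$ as $P$ acts on $\Phi^{b_+}S$ at $\nu=\ell+\kappa$.
\end{lemma}

\begin{proof}
Extend each derivation $\eta$ of $S_\Phi$ to $A_\Phi$ by $\eta(u_i)=\eta(\Phi)u_i/(2\Phi)$. This defines a homomorphism $D_{S_\Phi}\to D_{A_\Phi}$ whose image commutes with $\Theta$. It acts on $S_\Phi\otimes H_\ell$ as on a sum of copies of $\Phi^{\ell/2}S_\Phi$.

Send $P\in\cB$ to $\Phi^{-(m-1)/4}P\,\Phi^{(m-1)/4}$, with $\Theta$ in place of $\nu^2$. At $\nu=\ell+\kappa$ we have $b_+=\frac{\ell}{2}+\frac{m-1}{4}$, so this operator acts as described. It preserves $A$ and therefore lies in $D_A$.
\end{proof}

Call a polynomial in $T$ and $\nu$ \emph{admissible} if it is even in $\nu$ and is a nonzero multiple of a product of factors $T+a\nu+b$, with $a,b\in\mathbb{Q}$. The next lemma is where the reflection group is used.

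\begin{lemma}\label{l:dunkl}
\begin{enumerate}[\rm (a)]
\item There are admissible $\beta_1,\beta_2$ with $\beta_1(\epsilon,\nu)\in S_+\cB$ and $\beta_2(\epsilon,\nu)\in\cB S_+$, where $S_+$ is the homogeneous maximal ideal of $S$.
\item For each nonzero homogeneous $h\in S$, there is $P\in D_A$ with $P(h)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=\prod_\alpha\alpha$, and let $w_\alpha$ be the reflection fixing $\{\alpha=0\}$. Let $y_1,y_2$ be coordinates on $\fh$. Set $c=\nu+\frac12$ and
\[
\nabla_i=\del_{y_i}-c\sum_\alpha\frac{\del_{y_i}(\alpha)}{\alpha}\,w_\alpha\,.
\]
Let $\mathcal{H}$ be the subalgebra of $D_{\C[\fh]_\delta}[\nu]\rtimes W$ generated by $\nu$, $W$, the $y_i$, and the $\nabla_i$.

Let $W$ act trivially on the symbol $\delta^c$, and by the determinant on the symbol $\delta^{-c}$. For $h\in\C[\fh]$,
\[
\nabla_i(h\,\delta^{\pm c})=\Bigl(\del_{y_i}h\pm c\sum_\alpha\del_{y_i}(\alpha)\,\frac{h-w_\alpha h}{\alpha}\Bigr)\delta^{\pm c}\,.
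\]
So $\mathcal{H}$ preserves $\C[\fh][\nu]\,\delta^{\pm c}$. The $W$-invariants of these two modules are $\delta^cS[\nu]=\Phi^{b_+}S[\nu]$ and $\delta^{1-c}S[\nu]=\Phi^{b_-}S[\nu]$. Let $\mathbf{e}\in\C W$ be the averaging idempotent. Each element of $\mathbf{e}\mathcal{H}\mathbf{e}$ has the form $P\mathbf{e}$ for a unique $P\in D_{S_\Phi}[\nu]$, and we have shown that $P\in\cB'$.

The element $\zeta=\sum_\alpha w_\alpha$ is central in $\C W$. Its eigenvalues are rational algebraic integers of absolute value at most $r$. Using $w_\alpha(\alpha)=-\alpha$, one computes
\begin{equation}\label{e:euler}
\sum_i y_i\nabla_i=\epsilon-c\zeta\quad\text{and}\quad\sum_i\nabla_iy_i=\epsilon+2+c\zeta\,.
\end{equation}
Put $\pi(T)=\prod_{\lambda=-r}^r(T-c\lambda)$ and $\fn=(y_1,y_2)$. By \eqref{e:euler}, $\pi(\epsilon)\in\fn\mathcal{H}$ and $\pi(\epsilon+2)\in\mathcal{H}\fn$. Since $\epsilon h=h(\epsilon+\deg h)$ for homogeneous $h$, induction gives
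\[
\prod_{j<l}\pi(\epsilon-j)\in\fn^l\mathcal{H}\quad\text{and}\quad\prod_{j<l}\pi(\epsilon+2+j)\in\mathcal{H}\fn^l\,.
\]
For large $l$ we have $\fn^l\subseteq S_+\C[\fh]$. Multiplying on both sides by $\mathbf{e}$ then places these two products in $S_+\cB'$ and $\cB'S_+$, respectively. Multiply each by its image under $\nu\mapsto-\nu$, and take even parts. This proves (a).

For (b), specialize to $\nu=\kappa$, so that $c=(m-1)/2\geqslant0$. By \eqref{e:euler}, $\sum y_i\nabla_i$ acts on $\C[\fh]_n\,\delta^c$ as $n+c(r-\zeta)$. This is invertible for $n>0$. So a suitable product of the $\nabla_i$ takes $h\delta^c$ to a nonzero multiple of $\delta^c$. Averaging gives an element $P_0+\nu P_1$, with $P_0,P_1\in\cB$, that takes $h\delta^c$ to $\delta^c$. The image of $P_0+\kappa P_1$ in $D_A$ takes $h$ to $1$.
\end{proof}

\subsection{A two-sided functional equation}

\begin{lemma}\label{l:sandwich}
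There are an admissible polynomial $b(s,\nu)$ and a finite dimensional subspace $V\subset\cB$ such that $b(n,\nu)\,\Phi^n\in V\Phi^{n+1}V$ for all $n\geqslant0$.
\end{lemma}

\begin{proof}
We apply one observation twice. Let $\beta_1,\beta_2$ be admissible, and let $\rho(s,\nu)$ be the resultant in $T$ of $\beta_1(T,\nu)$ and $\beta_2(T+s,\nu)$. Then $\rho$ is admissible, and
\[
\rho=\beta_1(T,\nu)A_1+\beta_2(T+s,\nu)A_2\quad\text{for some } A_1,A_2\in\C[T,s,\nu^2]\,.
\]
Whenever an operator $E$ satisfies $[E,h]=nh$, it follows that
\begin{equation}\label{e:resultant}
\rho(n,\nu)\,h=h\,\beta_1(E,\nu)\,A_1(E,n,\nu^2)+\beta_2(E,\nu)\,h\,A_2(E,n,\nu^2)\,.
\end{equation}
Below, $V$ denotes a finite dimensional subspace of $\cB$, independent of $n$, which we enlarge finitely many times.

First take $E=\epsilon$, with $\beta_1,\beta_2$ as in Lemma~\ref{l:dunkl}, and call the resultant $\rho_1$. By \eqref{e:resultant}, $\rho_1(\deg h,\nu)h\in V\,S_+h\,V$ for every homogeneous $h\in S$. Since $\nu^2$ is central, for each fixed $a$ we obtain
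\begin{equation}\label{e:origin}
\prod_{i<a}\rho_1(2rn+i,\nu)\;\Phi^n\in V\,S_{\geqslant a}\Phi^n\,V\,.
\end{equation}

Next, for $j=1,2$, let $\Phi_j=\del\Phi/\del z_j$ and set
\[
E=\frac{\Phi}{\Phi_j}\,\del_{z_j},\qquad \beta(T)=(T-b_+)(T-b_-),\qquad L=\Phi^{-1}\beta(E)\,.
\]
We have $[E,\Phi^n]=n\Phi^n$. For $h\in S_{\Phi_j}$,
\[
\beta(E)\bigl(\Phi^{b_\pm}h\bigr)=\Phi^{b_\pm}(E\pm\nu)Eh\in\Phi^{b_\pm+1}S_{\Phi_j}[\nu]\,.
\]
Thus $E$ and $L$ preserve $\Phi^{b_\pm}S_{\Phi_j}[\nu]$. Any polynomial in $E$, $L$, and $\nu^2$ therefore lies in $\cB$ after multiplication, on either side, by a large power of $\Phi_j$.

Apply \eqref{e:resultant} to $h=\Phi^n$, with $\beta_1(E)=\beta(E)=\Phi L$ and $\beta_2(E)=\beta(E+1)=L\Phi$. Call the resultant $\rho_0$. Multiplying on both sides by $\Phi_j^l$, for a large fixed $l$, gives
\[
\rho_0(n,\nu)\,\Phi_j^{2l}\Phi^n\in V\Phi^{n+1}V\,.
\]
As $\Phi$ has an isolated critical point, $(\Phi_1^{2l},\Phi_2^{2l})\supseteq S_{\geqslant a}$ for some $a$. Only finitely many degrees of $S$ occur in the derivation of \eqref{e:origin} for this $a$, so combining it with the last display proves the lemma.
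\end{proof}

It remains to remove the dependence of $b$ on $\nu$. For this we use multiplication by the $u_i$.

\begin{proposition}\label{p:sandwich}
There is an integer $k$ such that $\Phi^n\in D_A^k\,\Phi^{n+1}D_A^k$ for all large $n$.
\end{proposition}

\begin{proof}
We regard even polynomials in $\nu$ as operators on $A$ through $\nu^2\mapsto\Theta$. For such a polynomial $\phi$, put
\[
(\mathcal{T}\phi)(\nu)=\frac{(\nu+\kappa)\phi(\nu+1)+(\nu-\kappa)\phi(\nu-1)}{2\nu}\,,
\]
which is again an even polynomial. For $h\in H_\ell$ with $\ell>0$, the product $u_ih$ is the sum of an element of $H_{\ell+1}$ and $\Phi\,\del_{u_i}h/(2\ell+m-2)$. For $\ell=0$ it lies in $H_1$. Euler's identity now gives
\begin{equation}\label{e:shift}
\sum_iu_i\,\phi\,u_i=\Phi\,\mathcal{T}\phi\quad\text{in }D_A\,.
\end{equation}

For $j\geqslant0$, let $\fa_j$ be the ideal of all $\phi\in\C[s,\nu^2]$ for which there is a $k$ with
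\[
\phi(n,\nu)\,\Phi^{n-j}\in D_A^k\,\Phi^{n+1}D_A^k\quad\text{for all large }n\,.
\]
Iterating Lemma~\ref{l:sandwich} inside $\cB$, and using \eqref{e:shift}, we get
\[
\prod_{i=0}^jb(s-i,\nu)\in\fa_j\quad\text{and}\quad\mathcal{T}\fa_{j+1}\subseteq\fa_j\,.
\]
Let $Z_j$ be the set of common roots $\nu$ of $\fa_j$, over $\C(s)$. Every element of $Z_j$ satisfies
\begin{equation}\label{e:root}
s-i+a\nu+a'=0
\end{equation}
for some $0\leqslant i\leqslant j$ and one of the finitely many factors $s+a\nu+a'$ of $b$. In particular, $Z_j\subseteq\C(s)\smallsetminus\C$.

We claim that $\nu_0\in Z_j$ implies $\nu_0+1\in Z_{j+1}$ and $\nu_0-1\in Z_{j+1}$. Otherwise some $\phi\in\fa_{j+1}\otimes\C(s)$ is nonzero at one of these points. Since $\nu_0\neq0$, we may multiply $\phi$ by an even polynomial so that it vanishes at exactly one of them. Since also $\nu_0\neq\pm\kappa$, we then have $(\mathcal{T}\phi)(\nu_0)\neq0$, a contradiction.

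Suppose $\nu_0\in Z_0$, say $s+a\nu_0+a'=0$. Here $a$ is a nonzero rational number. By the claim, $\nu_j=\nu_0-j\operatorname{sgn}(a)$ lies in $Z_j$ for every $j$. Comparing coefficients of $s$ in \eqref{e:root} shows that the factor responsible for $\nu_j$ has the form $s+a\nu+a''$, with
\[
a''-a'=i+|a|j\geqslant|a|j\,.
\]
This is impossible for large $j$. Hence $Z_0$ is empty, and $\fa_0$ contains a nonzero polynomial in $s$ alone.
\end{proof}

\begin{theorem}\label{t:positive}
If $R$ is a simple singularity, then there are $N,k$ such that $\m^N\subseteq D^{kn}\m^nD^{kn}$ for all $n\geqslant1$. Moreover, $R$ is a simple $D$-module.
\end{theorem}

\begin{proof}
First let $R$ be the localization of $A$ at the origin. Proposition~\ref{p:sandwich} gives $N_0$ and $k$ with
\[
\Phi^{N_0}\in D^{kn}\,\Phi^{N_0+n}D^{kn}\subseteq D^{kn}\m^nD^{kn}\quad\text{for all }n\geqslant 1\,.
\]
The ideal $R\cap D\Phi^{N_0}D$ is nonzero and stable under derivations, so it contains some $\m^N$. Thus $\m^N\subseteq D^{k'}\Phi^{N_0}D^{k'}$ for some $k'$, and the inclusion follows after enlarging $k$. By Lemma~\ref{l:dunkl}(b), for every $n$ some operator takes an element of $\m^n$ to a unit.

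Both properties depend only on the completion of $R$. Indeed, by \ref{c:basics}, composition and evaluation of operators of bounded order are continuous. So the completion of the submodule $D^a\m^nD^a\subseteq D^{2a}$ is the corresponding submodule for $\widehat R$, and inclusions can be checked after completion. Likewise, an operator on $\widehat{R}$ and an element of $\widehat\m^n$ can be approximated over $R$.

The two properties therefore hold for every simple $R$. A nonzero $D$-stable ideal contains a power of $\m$, so by the second property it is $R$.
\end{proof}

\subsection{Existence of Bernstein--Sato polynomials}

The following argument is modeled on Bernstein's proof \cite{Ber}, with the order filtration in place of the Bernstein filtration.

\begin{proposition}\label{p:onesided}
Suppose $\m^N\subseteq D^{kn}\m^nD^{kn}$ for all $n\geqslant1$. Then every nonzero $g\in R$ has a Bernstein--Sato polynomial.
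\end{proposition}

\begin{proof}
For a unit, take $P=g^{-1}$. So assume $g\in\m$. Extend scalars to $K=\C(s)$, and set
\[
M=(R_g\otimes K)\,g^s\quad\text{and}\quad M_j=(D\otimes K)\,g^{s-j}\,.
\]
Then $M$ is the increasing union of the $M_j$. We must show $g^{s-1}\in M_0$.

For $0\neq h\in\m$, the ring $R_h$ is a localization of a smooth algebra, so $g$ has a Bernstein--Sato polynomial in $R_h$. Applying this to generators of $\m$ gives $a_0,k_0$ with $\m^{a_0}g^{s-1}\subseteq(D^{k_0}\otimes K)g^s$. Shifting $s$ and using \ref{c:basics}, we obtain
\[
\m^{(a_0+k_0)n}g^{s-n}\subseteq M_0\quad\text{for all }n\geqslant0\,.
\]
So the image $F_n$ of $(R\otimes K)g^{s-n}$ in $M/M_0$ satisfies $\dim_KF_n\leqslant c_0n^d$ for a constant $c_0$. Also, $D^iF_n\subseteq F_{n+i}$.

Suppose $\m^NM_j\not\subseteq M_0$ for some $j$. Shifting $s$ shows that none of the modules $L_i=M_{ij}/M_{(i-1)j}$, for $i\geqslant1$, is killed by $\m^N$. Choose $v_i\in L_i$ with $\m^Nv_i\neq0$. By hypothesis, $\m^nD^{kn}v_i\neq0$ for all $n$. With $k_1=4e(d+1)k$, this implies $J^{[4n]}D^{k_1n}v_i\neq0$. Lemma~\ref{l:dimension} gives
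\[
\dim_K(D^{(k_1+2)n}\otimes K)\,v_i\geqslant\binom{n+d}{d}\,.
\]
Fix $I\geqslant1$, and choose $n_0$ so that $v_1,\dots,v_I$ lift to elements of $F_{n_0}$. Adding dimensions along the chain $M_{ij}/M_0$, we find
\[
I\binom{n+d}{d}\leqslant\dim_KF_{n_0+(k_1+2)n}\leqslant c_0\bigl(n_0+(k_1+2)n\bigr)^d\,.
\]
Letting $n\to\infty$ bounds $I$ by $d!\,c_0(k_1+2)^d$. This is absurd, since $I$ was arbitrary.

Hence $\m^NM\subseteq M_0$. In particular, $g^{s-1}=g^N\cdot g^{s-1-N}\in M_0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Theorem~\ref{t:positive} gives (1)$\Rightarrow$(2) and the final assertion. Proposition~\ref{p:onesided} gives (2)$\Rightarrow$(3), and (3)$\Rightarrow$(4) is immediate. Theorem~\ref{t:negative} gives (4)$\Rightarrow$(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:summand}]
We use the argument of \cite{AHN}. Let $R\subseteq T$ be the given inclusion, with $R$-linear retraction $\rho$. Any nonzero $g\in\m$ satisfies an equation \eqref{e:BS} in $T$. Restricting the coefficients of $P(s)$ to $R$ and composing with $\rho$ gives such an equation in $R$. Hence condition (4) of Theorem~\ref{t:main} holds. For a reductive quotient, localize the Reynolds operator to obtain $\rho$.
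\end{proof}

\begin{remark}
The hypothesis $d\geqslant2$ is needed. Let $\Gamma$ be the semigroup generated by coprime integers $a,b\geqslant 2$. The operator
\[
t^{-a}\prod_{i\in\Gamma,\ i-a\notin\Gamma}(t\del_t-i)
\]
preserves $\C[t^a,t^b]$ and provides a Bernstein--Sato polynomial for $t^a$, whether or not this plane curve singularity is simple.
\end{remark}

Proposition~\ref{p:modp} concerns ideals whose order grows with $p$, so it does not by itself produce a $D$-stable ideal in characteristic zero. This leaves the following open.

\begin{question}\label{q:simple}
In the setting of Notation~\ref{n:main}, suppose $R$ is a simple $D$-module. Must $R$ be a simple singularity?
\end{question}

\begin{thebibliography}{99}

\bibitem{AHJ} J.~\`Alvarez Montaner, D.~J.~Hern\'andez, J.~Jeffries, L.~N\'u\~nez-Betancourt, P.~Teixeira, and E.~E.~Witt, \emph{Bernstein's inequality and holonomicity for certain singular rings}, preprint, 2021.

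\bibitem{AHN} J.~\`Alvarez Montaner, C.~Huneke, and L.~N\'u\~nez-Betancourt, \emph{$D$-modules, Bernstein--Sato polynomials and $F$-invariants of direct summands}, Adv. Math. \textbf{321} (2017).

\bibitem{AJN} J.~\`Alvarez Montaner, J.~Jeffries, and L.~N\'u\~nez-Betancourt, \emph{Bernstein--Sato polynomials in commutative algebra}, Commutative Algebra, Springer, 2021.

\bibitem{Ban} E.~Bannai, \emph{Fundamental groups of the spaces of regular orbits of the finite unitary reflection groups of dimension $2$}, J. Math. Soc. Japan \textbf{28} (1976).

\bibitem{BEG} Yu.~Berest, P.~Etingof, and V.~Ginzburg, \emph{Cherednik algebras and differential operators on quasi-invariants}, Duke Math. J. \textbf{118} (2003).

\bibitem{Ber} I.~N.~Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972).

\bibitem{BGG} I.~N.~Bernstein, I.~M.~Gel'fand, and S.~I.~Gel'fand, \emph{Differential operators on a cubic cone}, Russian Math. Surveys \textbf{27} (1972).

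\bibitem{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008).

\bibitem{Bjo} J.-E.~Bj\"ork, \emph{Rings of differential operators}, North-Holland, 1979.

\bibitem{BFI} R.-O.~Buchweitz, E.~Faber, and C.~Ingalls, \emph{A McKay correspondence for reflection groups}, Duke Math. J. \textbf{169} (2020).

\bibitem{Cou} S.~C.~Coutinho, \emph{A primer of algebraic $D$-modules}, Cambridge University Press, 1995.

\bibitem{DJM} R.~N.~Diethorn, J.~Jeffries, C.~Miller, N.~Packauskas, J.~Pollitz, H.~Rahmati, and S.~Vassiliadou, \emph{Resolutions of differential operators of low order for an isolated hypersurface singularity}, Michigan Math. J., published online 2024.

\bibitem{Dun} C.~F.~Dunkl, \emph{Differential-difference operators associated to reflection groups}, Trans. Amer. Math. Soc. \textbf{311} (1989).

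\bibitem{GLS} G.-M.~Greuel, C.~Lossen, and E.~Shustin, \emph{Introduction to singularities and deformations}, Springer, 2007.

\bibitem{HLS} A.~H\"oring, J.~Liu, and F.~Shao, \emph{Examples of Fano manifolds with non-pseudoeffective tangent bundle}, J. London Math. Soc. \textbf{106} (2022).

\bibitem{Izu} S.~Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. Res. Inst. Math. Sci. \textbf{21} (1985).

\bibitem{JL} J.~Jeffries and D.~Lieberman, \emph{Sandwich Bernstein--Sato polynomials and Bernstein's inequality}, arXiv:2403.13146.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Mal} D.~Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity}, Algebra Number Theory \textbf{15} (2021).

\bibitem{Tei} B.~Teissier, \emph{Vari\'et\'es polaires II: multiplicit\'es polaires, sections planes, et conditions de Whitney}, Lecture Notes in Math. \textbf{961}, Springer, 1982.

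\bibitem{Vig} J.-P.~Vigu\'e, \emph{Op\'erateurs diff\'erentiels sur les c\^ones normaux de dimension $2$}, C. R. Acad. Sci. Paris S\'er. A \textbf{278} (1974).

\end{thebibliography}

\end{document}
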